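# Eight particles and their scattering in the critical Ising model in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scaling limit of the critical planar Ising model in a magnetic field on a circle of length $L$. We prove that below any fixed energy, and up to errors exponentially small in $L$, every energy level is a state of finitely many particles with Zamolodchikov's eight $E_8$ masses, whose momenta are quantized by Zamolodchikov's $S$-matrix. Each of the eight particles, including the five above the two-particle threshold, occurs exactly once at each momentum. Every combination of particles occurs.

The main idea is to attach to each eigenvector a solution of the $E_8$ $T$-system by means of a conserved line defect. On the Ising side we control this defect through a gas of arcs and long-range percolation. On the $T$-system side we classify the solutions in large volume.

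## 1. Introduction and main results

### 1.1. Background

The critical planar Ising model has two relevant perturbations, and both are predicted to be exactly solvable. The thermal one is a theory of free massive fermions. Park, Virtanen and Webb [PVW] identified its doubled correlations with those of the sine-Gordon model at the free fermion point, by expanding around the critical point and continuing analytically in the coupling.

The magnetic perturbation has no free description. Zamolodchikov [Z] predicted that it consists of eight stable particles, with masses proportional to the Perron–Frobenius vector of $E_8$, and that they scatter elastically with an explicit $S$-matrix. Five of them are heavy enough to decay into two copies of the lightest, so their existence is a statement about eigenvalues embedded among multi-particle levels. The prediction is supported by numerics [YZ] and by Bethe ansatz computations for the dilute $A_3$ model, which is believed to be in the same universality class [BNW, Su]. Rigorously, the scaling limit was constructed in [CGN] and a mass gap was proved in [CJN1]. The particle structure is formulated as a conjecture in [CJN2].

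The goal of this article is to prove the prediction at all energies, in the finite-volume form in which an $S$-matrix is read off from the energy levels [Lü, YZ].

Several ingredients come from the physics literature.

- Perturbed defects as transfer matrices go back to [BLZ, Ru]. The defect we use, its conservation and its commutativity were found in perturbation theory by Ambrosino, Runkel and Watts [ARW].
- The closing of a fusion hierarchy of type $A_2^{(2)}$ on the $E_8$ $T$-system was observed by Suzuki [Su] for the dilute $A_3$ model.
- The thermodynamic Bethe ansatz (TBA) and its dilog computation are from [AlZ, KM, KP].
- Our convexity argument is the $g$-theorem of Friedan and Konechny [FK].

### 1.2. The magnetic Ising model

Let $\mathcal H$ be the Hilbert space of the Ising conformal field theory, with vacuum $|0\rangle$. Normalize the spin field by $\langle\sigma(w)\sigma(0)\rangle\sim|w|^{-1/4}$. On a circle of length $L$, put
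$$H=H_0-hV,\qquad V=\int_0^L\sigma(x)\,dx,\qquad H_0=\tfrac{2\pi}L\big(L_0+\bar L_0-\tfrac1{24}\big),\qquad P=\tfrac{2\pi}L(L_0-\bar L_0).$$
The operator $H$ is a form sum with compact resolvent (Section 2.1). The coefficients of its Dyson series are the scaling limits of lattice spin correlations [CHI]. We write $E_0=E_0(L)$ for its lowest eigenvalue. The spectrum of $LH$ depends only on $|h|L^{15/8}$.

### 1.3. The $E_8$ scattering theory

Let $G$ be the adjacency matrix of the diagram with edges $1-3-5-7-8-6-2$ and $4-8$. Write $b\sim a$ for adjacency, $\eta=\pi/30$, and $f^\pm(\theta)=f(\theta\pm i\eta)$. The eigenvalues of $G$ are $2\cos k\eta$ with $0<k<30$ coprime to $30$. The eigenvector for $2\cos\eta$ is
$$v\approx(1,\ 1.618,\ 1.989,\ 2.405,\ 2.956,\ 3.218,\ 3.891,\ 4.783).$$
Define matrices by $U_{-1}=0$, $U_0=1$ and $U_{j+1}+U_{j-1}=GU_j$, so that $U_{29}=0$ and $U_{28-j}=U_j$. Put
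$$\Phi_{ac}(\theta)=\prod_{k=-14}^{14}\Big(\frac{e^\theta-e^{ik\eta}}{e^\theta+e^{-ik\eta}}\Big)^{(U_{14-k})_{ac}},\qquad S_{ac}(\theta)=\prod_{b\sim a}\Phi_{bc}\big(\theta+\tfrac{i\pi}2\big).\tag{1.1}$$
This is the $E_8$ $S$-matrix. For example,
$$S_{11}(\theta)=\prod_{\alpha\in\{2/3,\,2/5,\,1/15\}}\frac{\sinh\theta+i\sin\pi\alpha}{\sinh\theta-i\sin\pi\alpha}.$$

The order of $\Phi_{ac}$ at $ik\eta$ is $(U_{14-k})_{ac}$ for every $k\in\mathbb Z$. Hence $\Phi_{ac}^+\Phi_{ac}^-=\prod_{b\sim a}\Phi_{bc}$ and $\Phi_{ac}(\theta+i\pi)\Phi_{ac}(\theta)=1$. Moreover $\Phi_{ac}$ is even, because $\sum_{j=0}^{28}U_j=2(2-G)^{-1}$ has even entries. Therefore $S_{ac}=(-1)^{1_{a=c}}e^{i\varphi_{ac}}$ on $\mathbb R$, with $\varphi_{ac}$ smooth, bounded and odd.

A *label* $\Lambda$ is a finite set of distinct pairs $(a_j,n_j)$ with $n_j\in\mathbb Z+\frac12(N_{a_j}-1)$, where $N_a$ is the number of pairs of species $a$. We call $(N_a)$ its *content*. Given masses $M_a$, the Bethe–Yang equations are
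$$M_{a_j}L\sinh\theta_j+\sum_k\varphi_{a_ja_k}(\theta_j-\theta_k)=2\pi n_j.\tag{1.2}$$
When $L$ is large compared with the number of particles, they have a unique real solution, by contraction. We put $E_\Lambda(L)=\sum_jM_{a_j}\cosh\theta_j$.

### 1.4. Main results

**Theorem 1.1.** *There is $\kappa>0$ such that, for every $h>0$ and with $M_a=\kappa h^{8/15}v_a$, there are integers $\mathfrak m(\Lambda)\ge0$ with the following properties.*

1. *For every $\bar E>0$ there is $c>0$ such that, for large $L$, the subspace $\{H-E_0\le\bar E\}$ has an orthonormal basis of joint eigenvectors of $H$ and $P$, each carrying a label $\Lambda$ with*
$$P=\sum_jM_{a_j}\sinh\theta_j,\qquad |E-E_0-E_\Lambda(L)|\le e^{-cL}.$$
*A label with $E_\Lambda(L)\le\bar E/2$ is carried by exactly $\mathfrak m(\Lambda)$ basis vectors.*
2. *$\mathfrak m(\Lambda)=1$ for the empty label and for every one-particle label of each of the eight species.*
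3. *For every content with at least two particles and every value of $\sum n_j\in\mathbb Z$, infinitely many labels have $\mathfrak m(\Lambda)\ge1$.*

One expects $\mathfrak m(\Lambda)=1$ for all labels, but we do not prove this for two or more particles. We also do not evaluate $\kappa$, and we do not construct scattering states in infinite volume.

The proof rests on one result about the Ising model and one about the *$T$-system*
$$T_a^+T_a^-=1+Y_a,\qquad Y_a=\prod_{b\sim a}T_b.\tag{1.3}$$
Put $\xi_\pm=M_1Le^{\pm\theta}/(4\cos\eta)$, $\xi=\xi_++\xi_-$ and $B_a=T_ae^{-v_a\xi}$. We call a solution *admissible* if the $T_a$ are entire, real on $\mathbb R$, satisfy $\log|T_a|\le C(1+|\xi_+|+|\xi_-|)$, and $B_1$ has positive finite limits at $\pm\infty$ along $\mathbb R$.

With $\Pi(\theta)=15/(2\pi\cosh15\theta)$, the TBA equation and its energy are
$$\log T_a^*=\Pi*\log(1+Y^*_a),\qquad \Delta(L)=-\sum_a\frac{M_a}{2\pi}\int\cosh\theta\,\log(1+1/Y_a^*)\,d\theta,\tag{1.4}$$
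where $\log B_a^*$ is required to be bounded. Finally, let $\gamma=15/(|v|^2\sin2\eta)$ and $f=-\frac{\tan\eta}{120}\sum_aM_a^2$.

**Theorem 1.2.**

1. *Every admissible solution has charges $Q^\pm\ge L\Delta(L)$, defined by*
$$\log B_a=-\gamma v_aQ^\pm/\xi_\pm+O(e^{-3|\theta|}),\qquad\theta\to\pm\infty.\tag{1.5}$$
*If no $T_a$ vanishes in $|\mathrm{Im}\,\theta|\le\eta$, then $T=T^*$ and $Q^\pm=L\Delta(L)$.*
2. *Fix $M_1$ and $\bar E$. For large $L$, every admissible solution with $Q^++Q^-\le2L\bar E$ has a label $\Lambda$ such that $Q^\pm=L\sum_jM_{a_j}e^{\pm\theta_j}+O(e^{-cL})$. The label is locally constant under continuous variation of $L$ and $T$. If it is empty, then $T=T^*$.*

**Theorem 1.3.** *There are $\kappa,C_0>0$ such that, for all $h,L>0$, the space $\mathcal H$ has an orthonormal basis of joint eigenvectors of $H$ and $P$, each with an admissible solution satisfying*
$$Q^\pm+fL^2+\tfrac\pi{12}=C_0\big(L(E\pm P)+\tfrac\pi{12}\big).\tag{1.6}$$
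*Counted with multiplicity, these solutions depend continuously on $L$. Along the analytic eigenvalue branch that starts from $|0\rangle$ as $L\to0$, the solution is $T^*$.*

*Proof of Theorem 1.1.* By (1.6) and Theorem 1.2(1), the branch carrying $T^*$ is a ground state. By Theorem 1.2(2), every eigenvector with bounded $E-E_0$ has a label, and $C_0(E-E_0)=E_\Lambda(L)+O(e^{-cL})$. By continuity, the multiplicity $\mathfrak m(\Lambda)$ of a label does not depend on the large parameter $L$.

If $\mathfrak m(\emptyset)>1$, two analytic branches would agree for all large $L$. They would then agree for small $L$, where the ground state is simple. So $\mathfrak m(\emptyset)=1$, and for large $L$ the gap is at least $M_1/(2C_0)$.

From these facts, Proposition 6.1 deduces that $C_0=1$. This proves item (1); the formula for $P$ is exact because both sides lie in $\frac{2\pi}L\mathbb Z$. Items (2) and (3) are then Proposition 6.2. ∎

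### 1.5. Structure of the article

In Section 2 we construct the defect and derive (1.3). In Section 3 we study the defect at large coupling. In Section 4 we analyze the $T$-system and prove Theorem 1.2, and in Section 5 we prove Theorem 1.3. In Section 6 we count states. By scaling, we take $L=2\pi$ in Sections 2, 3 and 5.

## 2. The conserved defect and its functional relations

### 2.1. Conformal blocks and tangles

We work on the cylinder $w=x+iy$, $x\in\mathbb R/2\pi\mathbb Z$. Put $\zeta=e^{3\pi i/8}$ and $\delta=-\zeta^2-\zeta^{-2}=\sqrt2$. We use Temperley–Lieb diagrams with loop weight $\delta$, modulo negligible ones. The simple objects are $1,\sigma,\psi$, with $\sigma\otimes\sigma=1\oplus\psi$ and $\sigma\otimes\psi=\sigma$. A crossing equals $\zeta+\zeta^{-1}\,\mathrm{cup}\circ\mathrm{cap}$ and is unitary.

We need three standard facts about the critical theory.

**(F1) Blocks** [NW; AS, (15)]. The chiral spin blocks form a Möbius covariant, multivalued holomorphic function $\Psi(w_1,\dots,w_{2n})\in\mathrm{Hom}(1,\sigma^{\otimes2n})$ of weight $1/16$, whose monodromy is given by the crossing. Pair the points by disjoint paths. In the orthonormal basis of fusion channels $p\in\{0,1\}^n$ with even sum, up to constant phases,
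$$\Psi_p(w)^2=2^{-n}\sum_{t\in\{\pm1\}^n}\prod_it_i^{p_i}\prod_{j<k}\Big(2\sin\frac{w_j-w_k}2\Big)^{s_js_k/4}.\tag{2.1}$$
Here the points of the $i$th pair carry charges $s=\pm t_i$.

A framed tangle $\mathcal T$ in cylinder $\times[-1,1]$, with top ends $w$ and bottom ends $w'$, has the *amplitude* $\langle\Psi(w'),\mathcal T\Psi(w)\rangle$. This is holomorphic in $w$ and antiholomorphic in $w'$. A vertical strand is a spin insertion.

**(F2) Sewing and unitarity** [HK1, Gui]. Cutting a tangle along $y=0$ writes its amplitude as the inner product of vectors attached to the two halves. Mirror halves give the same vector. If no strand crosses the cut, the vectors lie in $\mathcal H$. The *spin vectors* $\int g(w)\,\sigma(w_1)\cdots\sigma(w_n)|0\rangle$, with $g$ smooth and compactly supported in $0>y_1>\dots>y_n$, span a dense subspace.

**(F3) Modular invariance** [DSZ, HK2]. Spin correlations on a flat torus, defined as traces over $\mathcal H$, do not depend on the choice of basis of the period lattice.

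Let $r_j$ be the distance from $w_j$ to the nearest other point, capped at $1$. Onsager's electrostatic inequality (see [JSW]) bounds each product in (2.1) by $C^n\prod r_j^{-1/8}$. Thus
$$\|\Psi(w)\|\le C^n\prod_jr_j^{-1/16}.\tag{2.2}$$
Applying this to high powers of $e^{-\varepsilon H_0}\sigma(x)e^{-\varepsilon H_0}$ shows that this operator has norm $O(\varepsilon^{-1/8})$. Hence $V$ is infinitesimally form bounded. So $H$ is an analytic family in $h$ with compact resolvent, and $e^{-tH}$ is given by its Dyson series.

### 2.2. The defect

Choose disjoint arcs on a horizontal circle, allowing also the empty set and the whole circle. Draw a strand along each arc and turn each of its ends either up or down. The strands lie in the vertical wall over the circle and are framed by its normal. Give each top end the weight $\lambda\,dx$ and each bottom end the weight $\lambda'dx$. The sum over all such tangles is the defect $D(\lambda,\lambda')$. Note that $D(\lambda,\lambda')=D(-\lambda,-\lambda')$.

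**Lemma 2.1.** *Amplitudes with finitely many defects and Dyson strips converge absolutely and depend continuously on the heights of the defects. For a spin vector $\phi$, locally uniformly in $h$,*
$$\|e^{-H}D(\lambda,\lambda')\phi\|\le C_\phi\exp\big(C|\lambda|^{16/15}+C|\lambda'|^{16/15}\big).$$

*Proof.* By (F2), squared norms are amplitudes of doubled configurations. Use (2.2), measuring $r_j$ horizontally. For $n$ points on a circle, bounding $r_j^{-1/8}$ by a sum over the two adjacent spacings gives $\int\prod r_j^{-1/8}\le C^nn^{n/8}$. By Cauchy–Schwarz, the term with $k$ top ends, $k'$ bottom ends and $N$ Dyson spins is at most
$$C^{1+k+k'+N}|\lambda|^k|\lambda'|^{k'}|h|^N\,(k!\,k'!)^{-15/16}(N!)^{-7/8}.$$
Summing gives the bound, and dominated convergence gives continuity. ∎

Let $\mathcal C(w)$ be the change in an amplitude when the defect moves upwards across a spin at $w$. Let $J(w)$ be the defect $D(\lambda,0)$ at height $\mathrm{Im}\,w$ with one additional bottom end at $w$, of weight $1$.

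**Lemma 2.2.** *There is $\varsigma=\pm\sin\frac{3\pi}8$ such that, if $\lambda\lambda'=\varsigma h$, the defect can be translated freely inside a Dyson strip. For $\lambda'=0$ and $h=0$, away from the heights of other insertions,*
$$\lambda\,\mathcal C=-\varsigma(\partial_y+i\partial_x)J.\tag{2.3}$$

*Proof.* Let $y$ be the height of the defect. The integrand is annihilated by $\partial_y-i\sum_{\rm top}\partial_j+i\sum_{\rm bottom}\partial_j$. This vector field is tangent to collisions of two ends of the same kind. Collisions of an end with a spin have codimension two and integrable singularities. So Stokes' theorem leaves only two boundary terms, and the $y$-derivative is the insertion of
$$\oint(h\,\mathcal C+2i\lambda\lambda'\mathcal X)\,dx.$$
Here $\mathcal X$ is a colliding pair in the order (top, bottom) minus the pair in the opposite order.

If the pair bounds a vanishing arc, both orders give the same vertical strand and cancel. If it bounds a vanishing gap, the two orders are the two smoothings of a crossing. The jump $\mathcal C$ is the difference of the two crossings, so it equals $\pm(\zeta-\zeta^{-1})\mathcal X=-2i\varsigma\mathcal X$. This proves the first claim.

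The same computation with the bottom end held fixed gives $(\partial_y+i\partial_x)J=2i\lambda\mathcal X$, which is (2.3). ∎

The spin flip maps $h$ to $-h$, so we may assume $\mu:=\varsigma h>0$. From now on $\lambda\lambda'=\mu$ unless stated otherwise.

For spin vectors $\phi,\phi'$, the defect can be moved to either side of $e^{-tH}$ in $\langle\phi',De^{-tH}\phi\rangle$. By uniqueness of Dirichlet series in $t$, it defines a matrix on each eigenspace of $H$, and parallel defects act by the product of their matrices. These matrices commute with $P$. They are self-adjoint for real $\lambda$, by (F2). On spectral subspaces of finite dimension they depend continuously on $h$.

### 2.3. Fusion

More generally, a defect is an object $X$ with morphisms $u:X\to\sigma\otimes X$ and $u':X\to X\otimes\sigma$, which emit top and bottom strands. Closing the loop is a trace. So if $X'\subset X$ is invariant under $u$ and $u'$, then $D_X=D_{X'}+D_{X/X'}$. Our defect is $X(\lambda)=\mathsf e\oplus\mathsf s$, with $\mathsf e=1$ and $\mathsf s=\sigma$, where $u$ and $u'$ are $\lambda$ and $\lambda'$ times the identity or the cup. Parallel defects brought together give the tensor product, in which an emitted strand crosses the factors in its way.

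Write $t_k$ for the defect with $\lambda^2$ multiplied by $e^{i\pi k/8}$ and $\mu$ fixed, so that $t_{k+16}=t_k$.

**Proposition 2.3.** *The matrices $D(\lambda,\mu/\lambda)$ commute with each other, and*
$$t_{-6}t_0t_6-t_{-6}t_{-5}-t_5t_6+1=t_{-3}t_3-t_8.\tag{2.4}$$

*Proof.* The object $X(\lambda_1)\otimes X(\lambda_2)$ has summands $(\mathsf{ee},\mathrm{cup})$ of type $1$, summands $(\mathsf{se},\mathsf{es})$ of type $\sigma$, and one summand of type $\psi$. Resolving the crossing gives
$$u_{1\to\sigma}=\begin{pmatrix}\lambda_1&-\zeta^{-3}\lambda_2\\\lambda_2&\lambda_1\end{pmatrix},\qquad u_{\sigma\to1}=\begin{pmatrix}\lambda_1&\lambda_2\\-\zeta^3\lambda_2/\delta&\lambda_1/\delta\end{pmatrix},$$
$$u_{\sigma\to\psi}=(\zeta^{-1}\lambda_2,\ \lambda_1),\qquad u_{\psi\to\sigma}=(\zeta\lambda_2,\ \lambda_1)^{\mathsf T}.$$
The opposite convention for the crossing replaces $\zeta$ by $\zeta^{-1}$, which does not change (2.4). Rotating the diagrams by $\pi$ about the $x$-axis shows that $u'$ has the same matrices, with $(\lambda_2',\lambda_1')$ in place of $(\lambda_1,\lambda_2)$ and with $\mathsf{se}\leftrightarrow\mathsf{es}$.

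*Commutativity.* Let $\rho=\lambda_2/\lambda_1=\lambda_1'/\lambda_2'$, and let tildes denote the exchange $\lambda_1\leftrightarrow\lambda_2$. Put
$$N=\begin{pmatrix}\rho(\zeta^2-1)&\zeta(\rho^2-1)\\\zeta(\rho^2-1)&\rho(\zeta^2-1)\end{pmatrix}.$$
Consider the map acting by $\tilde u_{1\to\sigma}^{-1}Nu_{1\to\sigma}$, $N$ and $\zeta^2\rho^2-1$ on types $1$, $\sigma$ and $\psi$. Multiplying out shows that it intertwines $u$ and $\tilde u$. It also intertwines $u'$ and $\tilde u'$, because $N$ commutes with $\mathsf{se}\leftrightarrow\mathsf{es}$. For generic $\rho$ it is invertible, and continuity gives commutativity for all $\rho$. This map is the $R$-matrix of the dilute loop model [Ni].

*Fusion.* For $\rho=\zeta$, the summands $\mathsf{se}-\mathsf{es}$ and $\mathrm{cup}-\zeta^{-2}(\zeta-1)\mathsf{ee}$ span an invariant subobject. It is isomorphic to $X(\lambda)$ with $\lambda^2=-\lambda_1\lambda_2$ and the same $\mu$.

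Let $\lambda_j=\zeta^{j-1}\lambda_1$, and let $X_k$ be the quotient of $X(\lambda_1)\otimes\dots\otimes X(\lambda_k)$ by these subobjects in all adjacent pairs of factors. In $X_k$ the symbols $\mathsf s$ and $\mathsf e$ commute, and a cup equals $\zeta^{-2}(\zeta-1)\mathsf{ee}$. For $k=2,3$ this leaves $1\oplus\sigma\oplus\psi$.

With $[k]=(\zeta^k-1)/(\zeta-1)$, the components $1\to\sigma$, $\sigma\to1$, $\sigma\to\psi$ and $\psi\to\sigma$ of $u/\lambda_1$ are
$$[k],\qquad-\frac{\zeta^{-2}+\zeta^{k+1}}\delta,\qquad[k-1],\qquad-\frac{\zeta^{-2}+\zeta^{k+2}}{\delta+1}.$$
For the last entry with $k=3$, one uses that $\mathsf{sss}$ projects to $\mathsf{see}$ by $\frac{\zeta-1}{\zeta^2(\delta+1)}(\mathrm{cap}\otimes1+1\otimes\mathrm{cap})$. The components of $u'/\lambda_k'$ are the same.

Since $\zeta^8=-1$, the product of the first two entries, and that of the last two, are both multiplied by $\zeta$ when $k$ goes from $2$ to $3$. After rescaling the three summands, $X_3(\lambda_1)\cong X_2(\zeta^{1/2}\lambda_1)$.

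Now let the three factors be $t_{-6},t_0,t_6$. The subobject in the first two factors is $t_5$. There is a map from $t_5\otimes t_6$ to $t_{-6}\otimes X_2$ with cokernel $X_3$. Its kernel has the class
$$(1+\sigma)^2-(1+\sigma)(1+\sigma+\psi)+(1+\sigma+\psi)=1,$$
so it is the trivial defect. Here $D_{X_2}=t_0t_6-t_{-5}$ and $D_{X_3}=t_{-3}t_3-t_8$. Additivity gives (2.4). ∎

### 2.4. The $E_8$ $T$-system

Put $\beta=\lambda^{16/15}=\mu^{8/15}e^\theta$ and $\beta'=(\lambda')^{16/15}=\mu^{8/15}e^{-\theta}$. For $\mu=0$ take $\beta=e^\theta$ and $\beta'=0$. A joint eigenvalue of the defects is an entire function $t(\theta)$, real on $\mathbb R$, with $t_k=t(\theta+2ik\eta)$.

**Proposition 2.4.** *A nonconstant joint eigenvalue $t$ is the component $T_1$ of a solution of (1.3), whose components are polynomials in shifts of $t$ and are real on $\mathbb R$.*

*Proof.* Let $p_k=t_{k-3}t_{k+3}-t_{k+8}$. Every identity below also holds after shifting all indices or reversing their signs. Equation (2.4) reads
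$$t_{-6}p_3=p_0+t_5t_6-1.\tag{2.5}$$
It gives $p_{-3}p_3=t_0p_0+p_8$. Use this for $p_0p_{-6}$, and use (2.5) for $t_9p_0$, $t_7p_0$ and $t_{-2}p_5$. The result is
$$p_0\,(t_9p_{-3}-t_{-2}p_{-6}+t_7-t_0)=0.$$
If $p\equiv0$, then $t_0t_1=1$, so $t$ has period $4i\eta$ and is constant by Lemma 2.1. Hence the bracket vanishes, and we can define
$$r_{1/2}=t_3p_{-1}-t_{-4}=t_{-2}p_2-t_5.\tag{2.6}$$

Write $[\cdots]$ for the tridiagonal determinant with the listed diagonal and with off-diagonal entries $1$. Substituting (2.5) and (2.6) gives in turn
$$\begin{aligned}
[t_{-1},t_0,t_1]&=p_2p_{-2}-t_8&&\text{(expand }p_2),\\
[t_{-1},\dots,t_2]&=p_2r_{-1/2}-t_{-3}&&\text{(expand along }t_2),\\
t_5r_{-1/2}&=[t_0,t_1,t_2]+[t_{-3},t_{-2}]&&(r_{-1/2}=t_2p_{-2}-t_{-5}),\\
t_3r_{-1/2}&=[p_0,p_1]+p_{-2}&&(r_{-1/2}=t_{-3}p_1-t_4).
\end{aligned}$$
Expand $[t_{-2},\dots,t_2]$ along $t_{-2}$, expand $r_{1/2}r_{-1/2}$ by the first form in (2.6), and expand $[t_{-2},\dots,t_3]$ along $t_3$. The four identities then give
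$$[t_{-2},\dots,t_2]=r_{1/2}r_{-1/2}-1=[p_{-1},p_0,p_1],\qquad[t_{-2},\dots,t_3]=r_{1/2}[p_0,p_1].\tag{2.7}$$

Let $T_1,T_3,T_5,T_7,T_8$ be the determinants of $1,\dots,5$ consecutive $t$'s. Let $T_2=p$, $T_6=[p,p]$ and $T_4=r$. Center all of them at $\theta$. Determinants $K_n$ of $n$ consecutive entries satisfy $K_n^+K_n^-=1+K_{n-1}K_{n+1}$. Together with (2.7), this is (1.3). ∎

At $\lambda=\lambda'=0$ the vacuum has $t=1+\sqrt2$. This gives the positive constant solution of (1.3), which we denote by $(d_a)$.

## 3. The defect at large coupling

### 3.1. The gas of arcs

At $h=0$ the defect $D(\lambda,0)$ can be translated freely, so $D(\lambda,0)|0\rangle=Z(\beta)|0\rangle$ for a scalar $Z$. By (2.1), $Z=\sum_n\lambda^{2n}\int F(A)\,dA$, where $A$ is a union of arcs with endpoints $x_1,\dots,x_{2n}$ and
$$F(A)^2=\delta^{-n}\sum_\tau\prod_{j<k}|e^{ix_j}-e^{ix_k}|^{s_js_k/4}.\tag{3.1}$$
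Here $\tau$ is constant and equal to $\pm1$ on each arc and is zero elsewhere, and the $s_j$ are its jumps. For $\lambda>0$ these weights define a probability $\mathbb P$ on $A$.

Given $A$, the sum (3.1) is an Ising ferromagnet $\langle\cdot\rangle_A$ with one spin per arc and couplings
$$\mathcal J_{ij}=\frac14\int_{A_i}\int_{A_j}\frac{dx\,dx'}{|e^{ix}-e^{ix'}|^2}.$$
Let $\chi(A)=\langle(\int\tau)^2\rangle_A$, and let $g$ be the length of the longest gap.

**Proposition 3.1.** *For large $\beta$, we have $\mathbb E\chi\le C/\beta$ and $\mathbb P(g>r)\le C\beta e^{-c\beta r}$. Moreover, there is $m>0$ such that $Z(\beta)e^{-m\beta}$ decreases on $(0,\infty)$ to a positive limit.*

*Proof.* Divide the circle into $\lceil\beta\rceil$ cells of length $\ell$. Call a cell *good* if it contains an endpoint and its middle fifth misses $A$.

*Step 1: given $A$ outside a cell $I$, the cell is good with probability at least $c$.* Let $A^0$ be a good configuration with the given outside and with $k_0\in\{1,2\}$ endpoints in $I$. Require these to be at least $\ell/20$ from each other and from $\partial I$. Let $A$ have the same outside and $k$ endpoints in $I$. Match each $\tau$ on $A$ with a $\tau^0$ on $A^0$ that agrees with it outside $I$. Both have the same total charge $q$ in $I$, with $|q|\le2$.

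The factors of (3.1) internal to $I$ are at most $C^{k+1}\ell^{q^2/8}\prod r_j^{-1/8}$ for $\tau$, where $r_j$ is now capped at $\ell$. For $\tau^0$ they are at least $c\ell^{(q^2-k_0)/8}$.

Partial sums of the outside charges are bounded by $2$. Summation by parts therefore bounds the derivative of their potential at $x\in I$ by $C+\sum_{e\in\partial I}2/|x-e|$. Let $\ell_\pm$ be the distances from the extreme endpoints of $A$ in $I$ to the ends of $I$. Since $|\tau-\tau^0|\le2$, the interaction with the outside changes by a factor at most $C\ell^2/(\ell_-\ell_+)$. Thus
$$F(A)\le C^{k+1}\ell^{k_0/16}F(A^0)\,\frac{\ell}{\sqrt{\ell_-\ell_+}}\prod_jr_j^{-1/16}.$$
Integrate over $A$ and over $A^0$, using $\lambda\ell^{15/16}\asymp1$. This proves the claim, and the bound on $g$ follows.

*Step 2: percolation.* Given $A$, the Fortuin–Kasteleyn edges of the ferromagnet are dominated by Poisson edges of intensity $\frac12|e^{ix}-e^{ix'}|^{-2}$. Cut the circle at the midpoints of the cells and contract each segment to a vertex. Note that $|e^{ix}-1|^{-2}=\sum_k(x+2\pi k)^{-2}$.

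By Step 1, the clusters are dominated by those of a periodic quotient of independent percolation on $\mathbb Z$. This percolation has edge probabilities $p_r<1$, independent of $\beta$, with $r^2p_r\to\frac12$. Such a model does not percolate when $\limsup r^2p_r\le1$ [AN]. So ours is strictly subcritical, and its mean cluster size is finite [AB]. Passing to a quotient does not increase the mean cluster size. Hence $\mathbb E\chi\le C/\beta$.

*Step 3: convexity.* This is the argument of [FK]. Möbius covariance gives $\sum_j(\sin x_j\,\partial_j+\frac1{16}\cos x_j)F=0$. Integrate by parts against $\sum\cos x_j$ and use rotation invariance. With $\mathcal N=2n$, this gives $\mathbb E|\sum e^{ix_j}|^2=\frac{16}{15}\mathbb E\mathcal N$. Therefore
$$\big(\tfrac{16}{15}\big)^2\beta^2\partial_\beta^2\log Z=\mathrm{Var}\,\mathcal N-\mathbb E\Big|\sum e^{ix_j}\Big|^2=\iint(1-\cos(x-x'))\,\rho_2^{\mathsf T}(x,x')\,dx\,dx'.$$
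Here $\rho_2^{\mathsf T}$ is the truncated pair density of the endpoints. It is nonnegative, by (F2) applied to the reflection exchanging $x$ and $x'$. So $\log Z$ is convex. Its asymptotic slope $m$ is finite by Lemma 2.1 and positive because $Z$ is unbounded. Hence $Ze^{-m\beta}$ decreases.

*Step 4: the lower bound.* Let $\beta$ be an integer and consider the gas with parameter $n\beta$. With probability at least $c^n$, $n$ prescribed equally spaced cells are good. Condition on this and cut at their midpoints.

Removing the couplings across the cuts lowers $\log F$ by at most $\frac12\sum_{\rm cut}\mathcal J_{ij}\langle\tau_i\tau_j\rangle_A$. At most $nr$ pairs of segments at distance $r$ are separated by a cut, and their coupling is $O(r^{-2})$. By Step 2, the conditional mean of the loss is at most $Cn$.

Now dilate each block to a full circle. Since $|\sin nx|\le n|\sin x|$, Griffiths' inequality shows that its total weight is at most $Z(\beta)$. Jensen's inequality gives $Z(n\beta)\le(CZ(\beta))^n$, and letting $n\to\infty$ gives $Z(\beta)\ge e^{m\beta}/C$. ∎

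### 3.2. Bottom ends

**Proposition 3.2.** *There are bounded numbers $K_\beta$, independent of $h$, with $c/\beta\le K_\beta\to0$ as $\beta\to\infty$, such that the following holds locally uniformly in $h$.*

1. *Let $w,w_1,\dots,w_n$ have distinct nonpositive heights. Order insertions by height. Then the vectors*
$$\frac{e^{-H}J(w)\prod_j\sigma(w_j)|0\rangle}{\lambda K_\beta Z(\beta)}$$
*are bounded, locally uniformly in the points. As $\beta\to\infty$ they converge weakly to $e^{-H}\sigma(w)\prod_j\sigma(w_j)|0\rangle$.*
2. *For a spin vector $\phi$ and bounded $\lambda'$, the terms of $e^{-H}D(\lambda,\lambda')\phi$ with at least two bottom ends have total norm at most $C_\phi Z(\beta)\big(\mu^2\,\mathbb Eg^{11/8}+\lambda'^2\big)$.*

*Proof.* In a given term, let $A$ be the union of the arcs with two top ends. The other arcs lie in the gaps of $A$. Let $a_1,\dots,a_\nu$ be their top ends and $x'_1,\dots,x'_k$ their bottom ends.

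Contract $\Psi$ with the cups of $A$. This leaves a vector $\Psi_A$, which depends on the remaining top points $w_j$, namely the $a_i$ and the spins. By (2.1), the square of a component of $\Psi_A/F(A)$ is
$$\Big\langle\sum_sc_s\exp\Big(\frac14\sum_js_j\int\tau(x)\,\partial_x\log\sin\frac{w_j-x}2\,dx\Big)\Big\rangle_A,\tag{3.2}$$
where the $c_s$ are the terms of (2.1) for the $w_j$ alone. A point at distance $d$ from $A$ contributes at most $Cd^{-1/2}$ to the exponential, and so $Cd^{-1/4}$ to $\Psi_A$.

We compute norms by doubling. The two copies of the defect are at distance at least $2$, so their interaction changes (3.2) by a bounded factor. A spin at vertical distance $|y|$ from the defect is the nearest neighbour of at most two ends of each kind. Its total cost is therefore $C|y|^{-1/4-3/8}$, times its nearest-neighbour factor among the spins. This is integrable, and the Dyson series converges as in Lemma 2.1. So each term has norm at most
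$$C^{k+1}F(A)\prod_i\mathrm{dist}(a_i,A)^{-1/4}\,r(a_i)^{-1/16}\prod_jr(x'_j)^{-1/16},\tag{3.3}$$
where $r$ refers to ends of the same kind.

*Item (2).* Each $a_i$ lies in the same gap as its bottom end. By Cauchy–Schwarz, the integral over the $a_i$ is at most $(Cg^{1/4}g^{7/16})^\nu$. For the factor $r(a_i)^{-1/8}$ we used that each $a_i$ enters only two spacings. Integrating over the $x_j'$, we are left with
$$\sum_{k\ge2}C^k(\mu g^{11/16}+|\lambda'|)^k(k!)^{-15/16},$$
which gives the claim.

*Item (1).* Now there is one top end $a$, lying in the same gap as $w$. Put $d=\mathrm{dist}(a,A)$ and
$$W=\Big\langle\exp\Big(\frac14\int\tau(x)\,\partial_x\log|e^{ia}-e^{ix}|\,dx\Big)\Big\rangle_A^{1/2},\qquad K_\beta=\mathbb E\int W\,da.$$
Since $1\le W\le Cd^{-1/4}$, Step 1 above gives $c/\beta\le K_\beta\le C\,\mathbb Eg^{3/4}$ for large $\beta$. In (3.3) we may replace $d^{-1/4}$ by $W$, which proves boundedness.

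By density and dominated convergence, it remains to prove convergence for fixed spin positions off the defect. Fix $\varepsilon>0$. The configurations with $d^{-1/2}\chi>\varepsilon$ or $g>\varepsilon$ contribute to $K_\beta$ at most
$$C\varepsilon^{-1}\mathbb E[g^{1/4}\chi]+C\,\mathbb P(g>\varepsilon)=o(1/\beta).$$

For the other configurations, tilt $\langle\cdot\rangle_A$ by the exponential appearing in $W$. The density of the tilt is at most $Cd^{-1/2}$. By Griffiths' inequality, $\int\tau f$ then has second moment at most $C\varepsilon\|f\|_\infty^2$ for every bounded $f$. So (3.2) divided by $W^2$ tends to $\Psi_p^2$ as $\varepsilon\to0$.

To fix the sign of the square root, shrink all arcs of $A$ continuously to points. This decreases $d^{-1/2}\chi$, again by Griffiths' inequality, so the square stays close to $\Psi_p^2$ throughout. At the end, the normalized component equals $\Psi_p$. Hence $\Psi_A/(FW)$ is close to $\Psi$. Since $|a-\mathrm{Re}\,w|\le\varepsilon$, the remaining strand is close to a spin at $w$. ∎

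## 4. Solutions of the $T$-system – Proof of Theorem 1.2

In this section we also allow the *chiral case*, where $\xi_-=0$ and $\xi_+$ is a positive multiple of $e^\theta$. In both cases, (1.3) reads
$$B_a^+B_a^-=\prod_{b\sim a}B_b+e^{-2\cos\eta\,v_a\xi}.\tag{4.1}$$

### 4.1. A priori bounds

The kernel $\Pi$ has mass $\frac12$, and $\Pi*e^{z\theta}=e^{z\theta}/(2\cos z\eta)$. In the variables $\log B_a^*$, equation (1.4) is a contraction with ratio $\cos\eta$ for the norm $\max_a\|\cdot\|_\infty/v_a$ (compare [HR]). So it has a unique bounded solution. This solution satisfies $1\le B_a^*\le d_a$ and is real-analytic in $L$.

We also have $\log B^*=\mathcal K*\log(1+1/Y^*)$, where $\widehat{\mathcal K}(\omega)=(2\cosh\eta\omega-G)^{-1}$. The poles at $\omega=\pm i$ show that $B^*$ satisfies (1.5) with $Q^\pm=L\Delta(L)$.

For an admissible solution, the Poisson–Jensen formula in the strip $|\mathrm{Im}\,\theta|\le\eta$ gives
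$$\log|T_a|\le\Pi*\log|1+Y_a|\quad\text{on }\mathbb R,\tag{4.2}$$
with equality if $T_a$ has no zeros in the strip.

**Lemma 4.1.** *An admissible solution satisfies $|B_a|\le B_a^*$ on $\mathbb R$ and $|B_a|\le d_a$ for $|\mathrm{Im}\,\theta|\le\eta$.*

*Proof.* At each end where $\xi\to\infty$, let $q_a=\limsup\log^+|T_a|/(v_a\xi)$. By (4.2), $q_a$ is at most a weighted average of the neighbouring $q_b$. So all $q_a$ equal $q_1=1$.

Hence $w_a=(\log|T_a|-\log T_a^*)^+$ is $o(\cosh\theta)$, and it satisfies $w_a\le\Pi*\sum_{b\sim a}w_b$. The function $v_a\cosh\theta$ satisfies this with equality. A positive maximum of $w_a/(v_a\cosh\theta)$ is therefore impossible, so $w=0$. The second bound follows from (4.1) and the Phragmén–Lindelöf principle. ∎

**Lemma 4.2.** *Take a sequence of admissible solutions and real $\theta_n$ with $\xi(\theta_n)\to\infty$. Suppose no subsequence of $B_1(\theta_n+\cdot)$ tends to zero. Then the $B_a(\theta_n+\cdot)$ are locally bounded in $|\mathrm{Im}\,\theta|<16\eta$, and all their limit points are nonzero. If $B_1(\theta_n+\cdot)$ tends to a constant on $\mathbb R$, then all $B_a(\theta_n+\cdot)$ tend to $1$.*

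*Proof.* Suppose $B_b\to0$ in the open strip $|\mathrm{Im}\,\theta|<\eta$. By (4.1), each neighbour $B_a$ tends to zero on the boundary lines, and hence inside. By connectedness $B_1\to0$, which is excluded.

Suppose the $B_a$ are locally bounded up to a height $y\in[\eta,16\eta)$. Their limits are nonzero, so $\log|B_a|$ is bounded in $L^1_{\rm loc}$ below height $y$. Solve (4.1) for $B_a^+$. The last term in (4.1) is bounded up to height $15\eta$. So $\log^+|B_a|$ is bounded in $L^1_{\rm loc}$ below height $\min(y+\eta,16\eta)$. The sub-mean-value inequality gives local bounds there, and we iterate.

The limits satisfy $B_a^+B_a^-=\prod_{b\sim a}B_b$. If $B_1\equiv g$, then $B_3,B_5,B_7,B_8$ equal $g^2,g^3,g^4,g^5$, and $B_4B_6=g^6$. The equations at nodes $4$ and $6$ give $B_2=g^2$, so $B_6=g^4$. The equation at node $6$ now reads $g^8=g^7$. Hence $g=1$ and all $B_a=1$. ∎

Raising the shifted equations (4.1) to the powers $U_{14-k}$ and multiplying, we obtain
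$$B_a(\theta+\tfrac{i\pi}2)B_a(\theta-\tfrac{i\pi}2)=\prod_b\prod_{|k|\le14}\big(1+1/Y_b(\theta+ik\eta)\big)^{(U_{14-k})_{ab}}.\tag{4.3}$$

*Proof of Theorem 1.2(1).* By Lemma 4.2, $B_a\to1$ as $\mathrm{Re}\,\theta\to\infty$, uniformly for $|\mathrm{Im}\,\theta|\le\pi/2$. So $\log|B_a|$ is harmonic in a half-strip and even in $\mathrm{Im}\,\theta$. By (4.3), it is superexponentially small on the two sides. Hence $\log B_a=c_ae^{-\theta}+O(e^{-3\theta})$, and (4.1) shows that $c$ is proportional to $v$. This is (1.5); the argument at $-\infty$ is the same.

Lemma 4.1 gives $Q^\pm\ge L\Delta(L)$. If there are no zeros, equality in (4.2) and uniqueness give $T=T^*$. ∎

### 4.2. The chiral ground state

**Proposition 4.3.** *Let $T$ be a chiral admissible solution with $T_a\to d_a$ as $\mathrm{Re}\,\theta\to-\infty$ and $B_1\ge1$ on $\mathbb R$. Then $T=T^*$ and $Q^+=-\pi/12$. In particular, no $T_a$ vanishes in $|\mathrm{Im}\,\theta|\le\eta$.*

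*Proof.* Let $\mathcal L$ be the Rogers dilogarithm. The classical dilogarithm computation [KM] and the $E_8$ dilogarithm identity [Na] show that the charge of $T^*$ is $-\frac1\pi\sum_a\mathcal L(d_a^{-2})=-\frac\pi{12}$. Hence $-\frac\pi{12}\le Q^+\le0$. We claim that
$$\pi Q^+\equiv-\sum_a\mathcal L(d_a^{-2})\pmod{2\pi^2},\tag{4.4}$$
which forces $Q^+=-\pi/12$.

The $T_a$ have finitely many zeros near the strip. Perturb the real axis on a compact set to a path $\Gamma$ from $-\infty$ to a large real $X$, such that no $T_a$ vanishes on $\Gamma$ or $\Gamma\pm i\eta$. We compute $I=\mathrm{Re}\sum_a\int_\Gamma\log Y_a\,d\log(1+Y_a)$ in two ways, modulo $2\pi^2$.

First, the monodromy of the dilogarithm gives
$$I\equiv\sum_a\int_{d_a^2-1}^{Y_a(X)}\log y\,d\log(1+y).$$

Second, put $l_a=\log T_a$ and use (1.3). Shifting one of the two resulting terms by $-i\eta$ and integrating it by parts gives
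$$I=\mathrm{Re}\sum_{a,b}G_{ab}\Big(\int_\Gamma l_b\,dl_a^+-\int_{\Gamma-i\eta}l_b\,dl_a^++\big[l_a^+l_b\big]_{-\infty}^{X-i\eta}\Big).$$
Close the contour with the segment from $X-i\eta$ to $X$. A zero of $T_b$ contributes a multiple of $2\pi i\log Y_b^+$, and a zero of $T_a^+$ contributes a multiple of $2\pi i\log Y_a$. By (1.3), these values of $Y$ equal $-1$, so the contributions lie in $2\pi^2\mathbb Z$. Changes of branch add multiples of $4\pi^2$ and of $2\pi\,\mathrm{Im}\,l_a(X\pm i\eta)$. The latter have no constant term in their expansion in $\xi(X)$.

Insert $l_a=v_a(\xi-\gamma Q^+/\xi)+O(\xi^{-3})$ and compare constant terms. The vertical segment contributes $2\eta\sin2\eta\,|v|^2\gamma Q^+=\pi Q^+$. The endpoint term at $X-i\eta$ matches $\frac12\sum\log^2Y_a(X)$. The remaining constants give (4.4).

Now $z=\sum_av_a(\log B_a^*-\log|B_a|)$ is nonnegative and $O(e^{-3\theta})$. For $\varepsilon>0$ and large $\theta_0$, (4.2) gives $z\ge2(1-\varepsilon)\cos\eta\;\Pi*(z1_{\theta\ge\theta_0})$. Integrate this against $\phi=(e^{2\theta}-e^{2\theta_0})^+$, which satisfies $2\Pi*\phi\ge\phi/\cos2\eta$. Since $\cos\eta>\cos2\eta$, we get $\int\phi z=0$. By analyticity, $T=T^*$. Equality in (4.2) and $1+Y_a^*>0$ exclude zeros in the closed strip. ∎

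### 4.3. Large volume

*Proof of Theorem 1.2(2).* Constants below depend only on $M_1$ and $\bar E$.

*Step 1: the $B_a$ are not small.* Put
$$z_a=\min\big(\log B_a^*-\log|B_a|,\ \tfrac12\log T_a^*\big)\ge0,\qquad z=\sum_av_az_a.$$
For $0\le s\le\frac12\log Y$ we have $\log(1+Y)-\log(1+Ye^{-s})\ge(1-Y^{-1/2})s$. So (4.2) and (1.4) give
$$\nu:=z-2\cos\eta\;\Pi*((1-\varepsilon)z)\ge0,\qquad\varepsilon=e^{-\frac12M_1L\cosh\theta}.$$
Integrating against $1$ gives $(1-\cos\eta)\int z\le\int\nu$.

Next integrate against $\cosh\theta$, which is fixed by $2\cos\eta\,\Pi*$. By (1.5), the boundary terms at infinity are a constant times $(Q^++Q^-)/L-2\Delta(L)$. Thus $\int\nu\cosh\theta\le C+\int\varepsilon z\cosh\theta$. For large $L$ these two bounds give $\int z\le C$.

Every unit interval therefore contains a point where all $|B_a|\ge c$. By Lemma 4.2, the $B_a$ are uniformly bounded for $|\mathrm{Im}\,\theta|\le15.99\eta$. On smaller strips they are bounded below outside small discs around their zeros, and the number of zeros per unit length is bounded.

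*Step 2: Blaschke products.* For $|\mathrm{Im}\,\theta|\le0.95\eta$, the right side of (4.3) is $1+O(e^{-cL\cosh\mathrm{Re}\,\theta})$ outside small discs. By the maximum principle, the left side satisfies this everywhere in $|\mathrm{Im}\,\theta|\le0.9\eta$.

So $B_a$ has no zeros at heights between $14.1\eta$ and $15.9\eta$, and it is unimodular on $\mathrm{Im}\,\theta=\pm\pi/2$ up to this error. Let $\mathcal B_a=\prod_\omega(e^\theta-e^\omega)/(e^\theta+e^{\bar\omega})$, the product being over the finitely many zeros of $B_a$ in $|\mathrm{Im}\,\omega|<\pi/2$. The Poisson formula and (4.3) give
$$B_a=\mathcal B_a\,(1+O(e^{-cL})),\qquad|\mathrm{Im}\,\theta|\le15.5\eta.\tag{4.5}$$
The coefficients of $e^{\mp\theta}$ at $\pm\infty$ agree to the same accuracy. Hence $\sum_\omega\cosh(\mathrm{Re}\,\omega)\cos(\mathrm{Im}\,\omega)\le C$. The zeros are thus bounded in number and lie in a fixed box with $|\mathrm{Im}\,\omega|\le14.1\eta$.

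*Step 3: classification.* By (4.1), the $\mathcal B_a$ satisfy $\mathcal B_a^+\mathcal B_a^-=\prod_{b\sim a}\mathcal B_b$ up to $O(e^{-cL})$ on a fixed disc. By the Łojasiewicz inequality, we can move their zeros by $O(e^{-c'L})$ within the box so that this relation becomes exact.

For $\omega$ with $|\mathrm{Im}\,\omega|\le\eta/2$, let $o_k\in\mathbb Z^8$ be the vector of orders of the exact solution at $\omega+ik\eta$. Then $o_{k+1}+o_{k-1}=Go_k$. There are no zeros or poles at heights between $14.1\eta$ and $15.9\eta$. So $o_{15}=0$, and $o_k=U_{14-k}o_{14}$ with $o_{14}\ge0$. Since $o_{16}=-o_{14}$, a nonzero $o_{14}$ requires $|\mathrm{Im}\,\omega|\le0.1\eta$. Comparing divisors and values at $+\infty$, the exact solution is
$$\prod_j\Phi_{aa_j}(\theta-\theta_j),\qquad|\mathrm{Im}\,\theta_j|\le0.1\eta.$$
From $\sum_{j=1}^{29}U_{j-1}\sin j\eta=15\,vv^{\mathsf T}/(|v|^2\sin\eta)$ we get
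$$\log\Phi_{ac}\sim-\frac{30\,v_av_c}{|v|^2\sin\eta}e^{-|\theta|}.$$
This gives the formula for $Q^\pm$.

*Step 4: quantization.* By (4.5), near the real axis,
$$Y_a(\theta+\tfrac{i\pi}2)=e^{iM_aL\sinh\theta}\prod_kS_{aa_k}(\theta-\theta_k)\,(1+O(e^{-cL})).\tag{4.6}$$
The function $T_{a_j}$ has a zero within $O(e^{-cL})$ of $\theta_j+14i\eta$. By (1.3), $Y_{a_j}=-1$ at distance $\eta$ above this zero.

Taking moduli in (4.6) gives $L|\mathrm{Im}\,\theta_j|\le C\max_k|\mathrm{Im}\,\theta_k|+O(e^{-cL})$. So the $\theta_j$ are real up to $O(e^{-cL})$. Taking arguments and using $S_{aa}(0)=-1$ gives (1.2) up to the same error.

The function (4.6) is injective on discs of radius $c/L$ around the $\theta_j$. So the zeros belonging to one species are simple and $c/L$-separated, and their $n_j$ are distinct. The label is determined by the zeros near height $14\eta$, so it is locally constant. If it is empty, there are no zeros in the strip and $T=T^*$. ∎

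## 5. The energy – Proof of Theorem 1.3

Take $\xi_+=m\beta$ and $\xi_-=m\beta'$, with $m$ from Proposition 3.1. This fixes $\kappa=\frac2\pi m\cos\eta\,|\varsigma|^{8/15}$.

By Propositions 2.4 and 3.1, $Z$ is the first component of a chiral admissible solution. Lemma 4.2 shows that $Ze^{-m\beta}$ decreases to $1$. Proposition 4.3 therefore applies and gives
$$\log Z=\xi_++\tfrac\pi{12}\gamma/\xi_++o(1/\beta).\tag{5.1}$$

**The energy relation.** Let $\Omega$ be a joint eigenvector of $H$, $P$ and the defects, with defect eigenvalue $t$. Choose a spin vector $\phi$, with smearing function $g$, such that $\langle\Omega,\phi\rangle\ne0$. We expand $D(\lambda,\lambda')\phi$ in the number of bottom ends and let $\theta\to+\infty$.

For the term with no bottom end, move the defect down across all spins of $\phi$. By (2.3) and integration by parts,
$$\big(D(\lambda,0)-Z\big)\phi=\frac\varsigma\lambda\sum_j\int\big((\partial_{y_j}+i\partial_{x_j})g\big)\,J(w_j)\prod_{k\ne j}\sigma(w_k)|0\rangle.$$
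By Proposition 3.2(1), this is asymptotic to $-\varsigma K_\beta Z\,(H_0+P+\frac1{24})\phi$ when paired with $\Omega$.

The term with one bottom end is $\lambda'\oint J\,\phi$, which is asymptotic to $\varsigma hK_\beta Z\,V\phi$. The remaining terms are $o(Z/\beta)$ by Proposition 3.2(2), because $\lambda'^2=O(\beta^{-15/8})$ and $\mathbb Eg^{11/8}=o(1/\beta)$. Adding the three contributions gives
$$t/Z=1-\varsigma K_\beta\big(E+P+\tfrac1{24}\big)+o(K_\beta).\tag{5.2}$$
Exchanging top and bottom gives the same statement as $\theta\to-\infty$, with $-P$ in place of $P$.

In particular $t$ is unbounded, and Proposition 2.4 and Lemma 2.1 produce an admissible solution. Since $\xi_+\xi_-=-\gamma fL^2$, equations (1.5) and (5.1) give
$$\log(t/Z)=-\gamma\big(Q^++fL^2+\tfrac\pi{12}\big)/\xi_++o(1/\beta).$$
Compare this with (5.2) for a state with $E+P\neq-\frac1{24}$. Since $K_\beta\ge c/\beta$, the product $\beta K_\beta$ has a nonzero limit, which depends neither on the state nor on $h$. This proves (1.6). The constant $C_0$ is positive because the charges are bounded below while $E$ is unbounded above.

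**The vacuum branch.** For small $h$ the ground state is simple and close to $|0\rangle$. Take $\phi=|0\rangle$ in Proposition 3.2. Since $\lambda'^2\le\mu$ for $\theta\ge0$, we get $|t/Z-1|\le C\mu$ uniformly in $\theta\ge0$. Also, $t$ is even.

Suppose that for a sequence $h_n\to0$ some $T_a$ has a zero $\theta_n$ with $|\mathrm{Im}\,\theta_n|\le\eta$. We may assume $\mathrm{Re}\,\theta_n\ge0$. If $\beta(\theta_n)$ is bounded, we obtain a zero of the chiral solution or of $d_a$, which contradicts Proposition 4.3. If $|\beta(\theta_n)|\to\infty$, then $B_1(\mathrm{Re}\,\theta_n+\cdot)\to1$ on $\mathbb R$, and Lemma 4.2 gives a contradiction.

So $T=T^*$ for small $h$. Both sides are real-analytic in $h$ along the eigenvalue branch, so the identity holds for all $h$. Continuity of the solutions follows from continuity of the defect matrices. ∎

## 6. Counting states

Let $\mathcal Z(L,R,x)=\mathrm{Tr}\,e^{-R(H-E_0(L))+ixP}$. By (F3) and the Dyson series, $e^{-RE_0(L)}\mathcal Z$ depends only on the lattice $L\mathbb Z+(x+iR)\mathbb Z$, up to rotation.

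**Proposition 6.1.** *We have $C_0=1$, so $E_0(L)=fL+\Delta(L)$. If $\ell$ is the length of a shortest nonzero vector of the lattice, then for large $R\le L$,*
$$\mathcal Z(L,R,x)=\exp\big(-LR\,\Delta(\ell)/\ell\big)\big(1+O(e^{-c\sqrt{LR}})\big).\tag{6.1}$$

*Proof.* By (1.6),
$$E_0(L)=\frac{fL+\Delta(L)}{C_0}+\frac{c'}L,\qquad c'=\frac\pi{12}\Big(\frac1{C_0}-1\Big).$$
For fixed large $R_0$, exchanging the two periods gives $\mathcal Z(L,R_0,0)\le C(R_0)e^{CL/R_0}$. We showed in Section 1.4 that the ground state is simple and has a uniform gap. Hence $\mathcal Z(L,R,x)=1+O(e^{-cR})$ for large $L$ and $R\ge L/2$.

Apply this to both descriptions of an $L\times2L$ torus. As $L\to\infty$ we get $c'=0$. Then apply it to a general lattice, taking a shortest vector as the spatial period. This gives (6.1). ∎

**Proposition 6.2.** *Items (2) and (3) of Theorem 1.1 hold.*

*Proof.* The masses are linearly independent over $\mathbb Q$, since the Galois conjugates of $v$ form an eigenbasis of $G$. So different contents have different *thresholds* $\sum N_aM_a$.

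Fix a content with $N\ge1$ particles and threshold $M$, and fix $n\in\mathbb Z$. Let $\nu_L$ be the counting measure of $H-E_0$ at momentum $P=2\pi n/L$. Let $\phi$ be smooth, equal to $1$ near $M$, and supported away from all other thresholds. We evaluate $\int F\,d\nu_L$ in two ways, where
$$F(E)=\phi(E)e^{it(E-M)},\qquad L\in[L_1,2L_1],\qquad t=L_1^{1/(10N)}.$$

*Step 1: the virial expansion.* Fix a large $K$. Iterating (1.4) writes $-\Delta(\ell)$, up to $O(e^{-K\ell})$, as a finite sum of integrals
$$\int\cosh\theta_1\,\mathcal G(\theta)\exp\Big(-\ell\sum_jk_jM_{a_j}\cosh\theta_j\Big)\,d\theta.$$
Here the $k_j\ge1$ are integers, and $\mathcal G$ is smooth, bounded and depends only on the differences of the $\theta_j$. The terms with one variable and $k_1=1$ have $\mathcal G=M_a/2\pi$.

Let $\sqrt L\le R\le2\sqrt L$. Up to $O(L^Ce^{-KR})$, the right side of (6.1) differs from $1$ only when $\ell=O(R)$. In that case $x=pL/q+y$ with $p,q$ coprime and $q$ bounded, and $\ell=q\sqrt{R^2+y^2}$. Shift all $\theta_j$ by a common imaginary angle. This turns $-LR\Delta(\ell)/\ell$ into $L/q$ times the same sum, with $\ell\cosh\theta_j$ replaced by $q(R\cosh\theta_j-iy\sinh\theta_j)$.

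Expand the exponential and project onto momentum $P$ by integrating in $x$. We obtain
$$\mathcal D(R):=\int e^{-RE}\,d(\nu_L-\nu_L')=O(L^Ce^{-KR}).\tag{6.2}$$
The measure $\nu_L'$ is a finite sum, with coefficients of polynomial size in $L$. Each nonvacuum term is the restriction to momentum $P$ of the image of a smooth density under a map
$$\theta\mapsto\sum_jk_jM_{a_j}(\cosh\theta_j,\sinh\theta_j),$$
with new integers $k_j\ge1$. Such a map is proper, and it is a submersion unless all $\theta_j$ coincide. So each term is smooth in $E$ away from its own threshold.

Terms with threshold different from $M$ therefore contribute $o(1)$ to $\int F\,d\nu_L'$. For $N=1$ the only other term is a unit atom at $\sqrt{M^2+P^2}$, so $\int F\,d\nu'_L=1+o(1)$. For $N\ge2$ the leading term is the product of $N$ one-particle terms, and the others are $O(L^{N-2})$. Stationary phase then gives $\int F\,d\nu_L'\sim c_N(L/\sqrt t)^{N-1}$, with $c_N\ne0$.

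*Step 2: from $\nu'_L$ to $\nu_L$.* By (6.1), $\mathcal Z(L,R_1,0)$ is bounded for $R_1=2M_1^{-1}\log L$. So the number of levels below a fixed energy is polynomial in $L$, and $\mathcal D$ is bounded on $\mathrm{Re}\,R\ge R_1$.

In this half-plane, the segment $[\sqrt L,2\sqrt L]$ has harmonic measure at least $cR_1/\sqrt L$ when seen from $2R_1+iu$ with $|u|\le\sqrt L$. The two-constants theorem and (6.2) give $|\mathcal D(2R_1+iu)|=O(L^{-cK})$ for such $u$.

The Fourier transform of $Fe^{2R_1E}$ is $O(L^C)$ with $C$ independent of $K$. For $|u|>\sqrt L$ it is smaller than any power of $|u|$. Taking $K$ large, we conclude that $\int F\,d(\nu_L-\nu'_L)=o(1)$.

*Step 3: averaging over $L$.* By Theorem 1.1(1),
$$\int F\,d\nu_L=\sum_{\Lambda:\ \sum n_j=n}\mathfrak m(\Lambda)F(E_\Lambda(L))+o(1).$$
Average over $L\in[L_1,2L_1]$ with a smooth probability weight.

Consider a label with a different content whose energy lies in $\mathrm{supp}\,\phi$. Its energy exceeds its threshold by a constant. By (1.2),
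$$L\,\partial_LE_\Lambda=-\sum_jM_{a_j}\frac{\sinh^2\theta_j}{\cosh\theta_j}+O(1/L)\le-c,$$
and all $(L\partial_L)^kE_\Lambda$ are bounded. Repeated integration by parts in $L$ shows that its average is smaller than any power of $t$. The total multiplicity is polynomial in $L_1$, so these labels together contribute $o(1)$.

Only labels with the chosen content remain. For $N=1$ there is exactly one of them, and we get $\mathfrak m(\Lambda)=1$. For $N\ge2$ their sum is unbounded as $L_1\to\infty$, so infinitely many of them have $\mathfrak m(\Lambda)\ge1$. ∎
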